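\documentclass[a4paper,12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\Sine}{\mathrm{Sine}}
\newcommand{\Airy}{\mathrm{Airy}}
\newcommand{\SLE}{\mathrm{SLE}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{{\Large\bf Beta-ensembles with a continuous index and the duality $\beta\leftrightarrow 4/\beta$ for all real $\beta$.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The central charge attached to a beta-ensemble does not change when $\beta$ is replaced by $4/\beta$. We show that, for {\it every real} $\beta>0$, this duality is a property of the random points themselves. The label of an eigenvalue can be made a real variable, so that the integer labels carry the $\beta$-ensemble and the multiples of $2/\beta$ carry the $4/\beta$-ensemble. In the bulk, the $\Sine_\beta$ and $\Sine_{4/\beta}$ processes are obtained by sampling one monotone process with stationary increments along two lattices. At the soft edge, the $\Airy_\beta$ and $\Airy_{4/\beta}$ processes can be coupled so that their points interlace in a deterministic order, which is aperiodic for irrational $\beta$. Both results come from an explicit flow of random conformal maps, built from Schramm-Loewner curves, which generates two dual Jacobi ensembles at once.
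\end{abstract}

\section{Introduction}

A beta-ensemble~\cite{Dy} is a system of $N$ random points on the line with density proportional to
\begin{equation}\label{ens}
\prod_{i<j}|x_i-x_j|^{\beta}\prod_{i}e^{-V(x_i)} .
\end{equation}
We write $\kappa=\beta/2$. The integrals of \eqref{ens} obey Virasoro constraints with central charge $1-6(1-\kappa)^2/\kappa$~\cite{AMOS}, a number which is the same for $\kappa$ and $1/\kappa$. In the language of conformal field theory, the particles of the $\beta$- and $4/\beta$-ensembles are the two screening charges of one Coulomb gas~\cite{DF}.

The classical ensembles have local limits for all $\beta>0$. In the bulk the limit is the stationary process $\Sine_\beta$, of intensity $1/2\pi$~\cite{VV}. At the soft edge it is the process $\Airy_\beta=(\alpha_1>\alpha_2>\dots)$, the negative of the spectrum of the stochastic Airy operator~\cite{RRV}. The distribution function of $\alpha_1$ is the Tracy-Widom law $F_\beta$. It is the boundary value $F_\beta(t)=\mathcal F(\kappa^{2/3}t,+\infty)$ of a solution of the quantum Painlev\'e II equation~\cite{BV}
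\begin{equation}\label{qp}
\big(\kappa\partial_t+\partial_{xx}+(t-x^2)\partial_x\big)\mathcal F=0 .
\end{equation}
Rumanov~\cite{Ru} constructed Lax pairs for \eqref{qp} when $\kappa$ is an integer; see \cite{GIKM,IP} for later work. His open problems include the passage to all $\beta$ and the meaning of the symmetry $\kappa\leftrightarrow1/\kappa$. That symmetry, for all $\beta$, is the subject of this paper.

For general $\beta$ the duality is known as a property of formulas. It appears in averages of characteristic polynomials~\cite{De} and in asymptotic expansions of gap probabilities~\cite{FW}. To our knowledge, the published relations between the points themselves require $\kappa$ or $1/\kappa$ to be an integer. Mehta and Dyson~\cite{MD} found that every second eigenvalue of the circular orthogonal ensemble forms a circular symplectic ensemble, and Forrester and Rains~\cite{FR} obtained the analogues on the line. Forrester~\cite{Fo} proved, by evaluating a generalized Dixon-Anderson integral, that for integer $\kappa$ every $\kappa$-th point of a classical $4/\beta$-ensemble forms a $\beta$-ensemble. Vir\'ag~\cite[Question 6]{Vi} asked for an explicit coupling of the limiting operators that would explain this.

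If $\kappa$ is irrational, ``every $\kappa$-th point'' has no evident meaning. We give it one by making the label of a point a real variable. In the bulk we prove (Theorem~\ref{T4}) that for every $\beta>0$ there is a nondecreasing process $X(t)$, $t\in\R$, with stationary increments, such that
\[
\big(X(i)\big)_{i\in\Z}\ \text{ is }\Sine_\beta,\qquad
\big(\kappa X(j/\kappa)\big)_{j\in\Z}\ \text{ is }\Sine_{4/\beta},
\]
both seen from a typical point. At the soft edge we prove (Theorem~\ref{T3}) that $\Airy_\beta=(\alpha_i)$ and $\Airy_{4/\beta}=(\alpha^*_j)$ can be coupled so that
\[
\alpha_i\ge\kappa^{-2/3}\alpha_j^*\ \text{ if } i\le j/\kappa,\qquad
\alpha_i\le\kappa^{-2/3}\alpha_j^*\ \text{ if } i\ge j/\kappa .
\]
For example, when $\kappa$ is the golden ratio, the two spectra almost surely alternate according to the Fibonacci word. An interlacing of the same kind holds exactly for finite Jacobi ensembles (Theorem~\ref{T2}).

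All of this rests on one construction (Theorem~\ref{T1}). We define random conformal maps $\varphi_{t,t'}$ which compose as $\varphi_{t,t''}=\varphi_{t',t''}\circ\varphi_{t,t'}$ with independent factors. A step of length $1$ adds a point to a Jacobi $\beta$-ensemble, and a step of length $1/\kappa$ adds a point to a Jacobi $4/\beta$-ensemble. Each map uniformizes one side of a reweighted Schramm-Loewner (SLE) curve. The two ensembles appear when this curve is run in its two directions.

A link between SLE and beta-ensembles was first proposed by Cardy~\cite{Ca}. Our tools are the martingales of Schramm and Wilson~\cite{SW}, the calculus of SLE partition functions of Dub\'edat~\cite{Du1,Du2}, the flow line couplings of Miller and Sheffield~\cite{MS}, and the time reversal theorem conjectured by Zhan~\cite{Zh} and proved by Yu~\cite{Yu}. The form of our measures and their composition rule were suggested by the welding of quantum disks and quantum triangles~\cite{AHS,ASY}, where SLE weighted by conformal derivatives also occurs. No result on quantum surfaces is used below.

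The paper is organized as follows. Section 2 introduces the measures on curves and finds how they compose. In section 3 we construct the flow and identify the Jacobi ensembles in it. Sections 4 and 5 treat the soft edge and the bulk, and section 6 lists some open problems. Two technical arguments are given in the appendices.

\section{SLE curves and Coulomb functions}

In sections 2 and 3 we assume $\kappa>1$, and we put
\[
k=\frac4\kappa\in(0,4),\qquad \Delta(\rho)=\frac{\rho(\rho+4-k)}{4k}.
\]
Then $\Delta(\rho)=\Delta(k-4-\rho)$ and $\Delta(k)=\Delta(-4)=1$. The {\it Coulomb function} of charges $\rho_i$ at boundary points $z_i$ of the upper half-plane $\HH$ is
\begin{equation}\label{coul}
Z=\prod_{i<j}|z_i-z_j|^{\rho_i\rho_j/2k},
\end{equation}
where a point at $\infty$ is omitted. If $\sum\rho_i=k-4$, then $Z$ is M\"obius covariant with weight $\Delta(\rho_i)$ at $z_i$. Two charges $-4$ interact with exponent $\beta$, and two charges $k$ with exponent $4/\beta$.

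A {\it configuration} consists of a starting point $w$ and a target $e$ on $\partial\HH$, two charges at $w^-$ and $w^+$, and finitely many charges at other boundary points. For $e=\infty$, the associated $\SLE_k(\underline\rho)$ curve $\eta$ is generated by
\begin{equation}\label{sle}
\partial_tg_t=\frac2{g_t-W},\qquad dW=\sqrt k\,dB+\sum_i\frac{\rho_i\,dt}{W-V_i},\qquad dV_i=\frac{2\,dt}{V_i-W},
\end{equation}
with $W$ starting at $w$ and the $V_i$ at the charged points. Other targets are obtained by M\"obius maps. The Coulomb function of a configuration is computed by giving $w$ the charge $2$ plus the charges at $w^\pm$, and giving $e$ the charge that makes the total equal to $k-4$.

The two boundary arcs from $w$ to $e$ are the {\it sides}. On each side we form the partial sums of the charges, going from $w$ to $e$. In this paper all partial sums exceed $-2$. Then $\eta$ is almost surely a simple curve from $w$ to $e$, it misses any other given boundary point, and it does not touch an arc on which the partial sum is at least $k/2-2$; see \cite[Theorem 1.3 and sections 5, 7]{MS}. We call a side {\it free} if all its partial sums are at least $k/2-2$.

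Let $D$ be the component of $\HH\setminus\eta$ adjacent to a free side, and let $\psi:D\to\HH$ be conformal. Give the corner $w$ of $D$ the charge at $w^\pm$ that belongs to this side. Give the corner $e$ the charge that makes the total on $\partial D$ equal to $k-4$. Define $Z_D$ as the Coulomb function of the $\psi$-images of all charges on $\partial D$, multiplied by $\prod|\psi'(z_i)|^{\Delta(\rho_i)}$ over the charges other than the corners.

Suppose that two configurations differ only in the charges in the interior of one side. Suppose also that this side is free for both and has the same total charge in both. Then their laws $P,P'$ and Coulomb functions $Z,Z'$ satisfy
\begin{equation}\label{move}
\frac{Z}{Z_D(\eta)}\,P(d\eta)=\frac{Z'}{Z'_D(\eta)}\,P'(d\eta).
\end{equation}
Identities of this kind go back to \cite{Du1,Du2}. A proof of this one is in Appendix A.

\subsection{The basic measures}

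Let $c\ge0$, $\delta>0$ and $0<y<1$. Let $P_y$ be the law of the curve from $y$ to $\infty$ with the charges
\begin{equation}\label{basic}
c\ \text{ at }0,\qquad k-2\ \text{ at }y^-,\qquad 0\ \text{ at }y^+,\qquad \delta-2\ \text{ at }1 .
\end{equation}
The left side is free. On the right side the curve can touch only $(1,\infty)$. Let $z$ be the first point at which it does so, with $z=\infty$ if there is none. Let $D_0$ and $D_1$ be the components of $\HH\setminus\eta$ adjacent to $0$ and to $1$. Normalize conformal maps $\psi_i:D_i\to\HH$ by
\[
\psi_0:(0,y,\infty)\mapsto(0,1,\infty),\qquad \psi_1:(y,1,z)\mapsto(0,1,\infty),
\]
and put
\[
\lambda_0=\psi_0'(0),\qquad \lambda_1=\psi_1'(1),\qquad \varphi_\eta=\psi_0^{-1}.
\]
From now on $Z_{D_i}$ is computed with $\psi_i$.

By reflection, $\varphi_\eta$ is univalent in $\C\setminus[1,\infty)$. It maps $\HH$ into $\HH$ and its Herglotz measure is carried by $[1,\infty)$. Hence its Taylor coefficients at $0$ are nonnegative, and their sum is $\varphi_\eta(1)=y$. The Herglotz representation also shows that $\psi_1^{-1}$ is concave on $(0,\infty)$. Therefore
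\begin{equation}\label{lam}
\lambda_0\ge\frac1y\ge1,\qquad \lambda_1\ge\frac1{1-y}\ge1 .
\end{equation}

Write $c'=c+\delta$. For real $A,B$ we define the measures
\begin{gather}
\mu_y[c,c']=y^{c/2}(1-y)^{\delta/2-1}\,\lambda_0^{-\Delta(c)}\lambda_1^{-\Delta(\delta-2)}\,P_y,\label{mu}\\
\nu_{A,B}[c,c']=\int_0^1\lambda_0^A\,\lambda_1^B\,\mu_y[c,c']\,dy .\label{nu}
\end{gather}
The value $B_0=\Delta(k-2)=\Delta(-2)$ is distinguished, and we write $\nu_A=\nu_{A,B_0}$.

The prefactor in \eqref{mu} is the Coulomb function of \eqref{basic}. Suppose that the charge $c$ is redistributed over the left side, or the charge $\delta-2$ over the right side, and that this side is free before and after. By \eqref{move}, the new configuration satisfies, respectively,
\begin{equation}\label{spread}
ZP=Z_{D_0}\,\lambda_1^{\Delta(\delta-2)}\,\mu_y[c,c'],\qquad
ZP=\lambda_0^{\Delta(c)}\,Z_{D_1}\,\mu_y[c,c'] .
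\end{equation}

Now we run the curve backwards. Let $Q_y$ be the law of the curve from $\infty$ to $y$ with the charges $-c$ at $0$ and $2-\delta$ at $1$. Its two starting charges are $c+k-2$ on the side of $0$ and $\delta-2$ on the side of $1$. The target then has the charge $-4$. Yu's theorem~\cite[Theorem 1.1]{Yu} describes the time reversal of an $\SLE_k(\underline\rho)$ whose partial sums exceed $-2$. For our configurations it says that, as laws of unoriented curves,
\begin{equation}\label{yu}
Q_y=C\,(y\lambda_0)^{\Delta(-c)-\Delta(c)}\big((1-y)\lambda_1\big)^{\Delta(2-\delta)-\Delta(\delta-2)}\,P_y
\end{equation}
with a constant $C\in(0,\infty)$.

This constant does not depend on $y$. To check it, move the points $0,y,1$ to $-u,0,1$ by an affine map. Let $G:D_0\to\HH$ fix $-1,0,\infty$, so that $y\lambda_0$ becomes $uG'(-u)/|G(-u)|$. By \eqref{move}, each of the measures
\[
\frac{u^{c/2}(1+u)^{c(\delta-2)/2k}}{G'(-u)^{\Delta(c)}|G(-u)|^{c(k-2)/2k}}\,P,\qquad
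\frac{u^{2c/k}(1+u)^{c(\delta-2)/2k}}{G'(-u)^{\Delta(-c)}|G(-u)|^{c/k}}\,Q
\]
is independent of $u$. Since $\Delta(-c)-\Delta(c)=c/2-2c/k$, the constant in \eqref{yu} is the same for all $u$. So \eqref{yu} gives a second expression for the measure \eqref{mu}:
\begin{equation}\label{down}
C\,\mu_y[c,c']=y^{2c/k}(1-y)^{2(\delta-2)/k}\,\lambda_0^{-\Delta(-c)}\lambda_1^{-\Delta(2-\delta)}\,Q_y .
\end{equation}
Here the prefactor is the Coulomb function of the reversed configuration.

Each of the two expressions gives a finiteness criterion. In \eqref{mu}--\eqref{nu} with $B=B_0$, the exponent of $\lambda_1$ is $\delta(k-\delta)/4k$. By \eqref{lam},
\begin{equation}\label{fin1}
\nu_A[c,c']\ \text{ is finite if }\delta\ge k\text{ and }A\le\Delta(c).
\end{equation}
If \eqref{down} is used instead, the exponent of $\lambda_1$ is $-(4-\delta)(4-k-\delta)/4k$. Call the interval $[c,c']$ {\it short} if $\delta\le4-k$, and let $A_{\min}=\min_\rho\Delta(\rho)$. For a short interval and $A=A_{\min}$, \eqref{lam} bounds the density of $y$ by a multiple of $(1-y)^\gamma$, where
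\[
\gamma=\frac{2(\delta-2)}k+\frac{(4-\delta)(4-k-\delta)}{4k}=-1+\frac{\delta(k+\delta)}{4k}>-1 .
\]
Hence
\begin{equation}\label{fin2}
\nu_{A_{\min}}[c,c']\ \text{ is finite if }[c,c']\text{ is short.}
\end{equation}

\subsection{Composition}

Let $0\le c<c'<c''$, $\delta=c'-c$ and $\delta'=c''-c'$. Assume first that $d=\delta-k\ge0$. Fix $0<y<u<y'<1$ and place the charges
\[
c\ \text{ at }0,\qquad k\ \text{ at }y,\qquad d\ \text{ at }u,\qquad k\ \text{ at }y',\qquad \delta'-2\ \text{ at }1 .
\]
Let $Z$ be their Coulomb function. Let $\eta$ and $\eta'$ be the curves from $y$ and from $y'$ to $\infty$, where the charge $k$ at the starting point is split as in \eqref{basic}.

These curves are flow lines of one Gaussian free field, and we use their joint law $P$ from \cite[Theorems 1.1, 1.5 and section 7]{MS}. Under $P$ the curve $\eta$ lies to the left of $\eta'$. Given either curve, the other one is the $\SLE_k(\underline\rho)$ in the component containing its starting point, with the charges that lie on the boundary of this component. At the foot of the given curve this is the charge $k-2$ at $y'^-$, or the charge $0$ at $y^+$. As $d\ge0$, both sides of $\eta$ and the left side of $\eta'$ are free, for the marginal and for the conditional laws. In particular the two curves are disjoint.

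Let $\chi$ map the region between the curves onto $\HH$, with $(y,y',\infty)\mapsto(0,1,\infty)$, and put
\[
K=\chi'(u)^{\Delta(d)}\,(1-\chi(u))^{d(k-2)/2k}\,\lambda_0(\eta)^{\Delta(c)}\,\lambda_1(\eta')^{\Delta(\delta'-2)} .
\]
We compute $ZP$ in two ways.

Sample $\eta'$ first. Let $\psi_0$ be its left map, and mark images under $\psi_0$ with a tilde. The first formula in \eqref{spread} applies to $\eta'$, with
\[
Z_{D_0}=\lambda_0(\eta')^{\Delta(c)}\,\psi_0'(y)\,\psi_0'(u)^{\Delta(d)}\,\tilde Z .
\]
Here $\tilde Z$ is the Coulomb function of the charges $c,k,d,k-2$ at $0,\tilde y,\tilde u,1$. This is exactly the configuration that governs $\tilde\eta$ given $\eta'$. So we can apply the second formula in \eqref{spread} to $\tilde\eta$. The chain rule gives
\begin{equation}\label{way1}
ZP=K\cdot\mu_{y'}[c',c''](d\eta')\;\psi_0'(y)\,\lambda_1(\tilde\eta)^{B_0}\,\mu_{\tilde y}[c,c'](d\tilde\eta).
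\end{equation}

Next sample $\eta$ first. Let $\psi_1$ be its right map, and write $\hat\eta=\psi_1(\eta')$, $\hat y=\psi_1(y')$, $\hat u=\psi_1(u)$. The second formula in \eqref{spread} applies to $\eta$, with
\[
Z_{D_1}=\psi_1'(u)^{\Delta(d)}\,\psi_1'(y')\,\lambda_1(\eta)^{\Delta(\delta'-2)}\,\hat Z .
\]
Here $\hat Z$ is the Coulomb function of the charges $d,k,\delta'-2$ at $\hat u,\hat y,1$, which govern $\hat\eta$ given $\eta$. Applying the first formula in \eqref{spread} to $\hat\eta$, we get
\begin{equation}\label{way2}
ZP=K\cdot\mu_y[c,c''](d\eta)\;\psi_1'(y')\,\mu_{\hat y}[d,d+\delta'](d\hat\eta).
\end{equation}

Equate \eqref{way1} and \eqref{way2} and cancel $K$; the point $u$ disappears. Multiply by $\lambda_0(\eta)^A\lambda_1(\eta')^B$ and integrate over $y<y'$. We have $\lambda_0(\eta)=\lambda_0(\eta')\lambda_0(\tilde\eta)$ and $\lambda_1(\eta')=\lambda_1(\eta)\lambda_1(\hat\eta)$. The factors $\psi_0'(y)$ and $\psi_1'(y')$ are the Jacobians of $y\mapsto\tilde y$ and $y'\mapsto\hat y$. The result is
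\[
\nu_{A,B}[c',c''](d\eta')\;\nu_A[c,c'](d\tilde\eta)=\nu_{A,B}[c,c''](d\eta)\;\nu_{0,B}[d,d+\delta'](d\hat\eta).
\]

From now on we regard each $\nu$ as a measure on the maps $\varphi_\eta$. Let $m'*m$ denote the image of $m'\otimes m$ under composition, with the outer map taken from $m'$. Since $\varphi_\eta=\varphi_{\eta'}\circ\varphi_{\tilde\eta}$, integrating out $\hat\eta$ gives
\begin{equation}\label{comp}
\nu_{A,B}[c',c'']*\nu_A[c,c']=C\,\nu_{A,B}[c,c'']\qquad\text{if }c'-c\ge k,
\end{equation}
with a constant $C\in(0,\infty]$.

The restriction $c'-c\ge k$ can be removed, because an inner factor can be cancelled. Let $m,m_1,m_2$ be finite measures on our maps, with $m\ne0$ and $m_1*m=m_2*m$. If $\varphi=\sum p_jz^j$, the $j$-th coefficient of $\varphi\circ\phi$ is $\phi'(0)^jp_j$ plus a linear combination of $p_1,\dots,p_{j-1}$. Consider the operator $F\mapsto\int F(\varphi\circ\phi)\,m(d\phi)$ on polynomials of bounded degree in $p_1,\dots,p_l$. Order the monomials $p_{j_1}\cdots p_{j_r}$ by the weight $j_1+\dots+j_r$. The operator is then triangular, with positive diagonal entries $\int\phi'(0)^{j_1+\dots+j_r}m(d\phi)$, so it is invertible. Thus the Taylor coefficients have the same mixed moments under $m_1$ and $m_2$. They lie in $[0,1]$, so $m_1=m_2$.

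Now take $k\le c_0<\dots<c_n$ and consider the measures
\begin{equation}\label{chain}
\nu^{i}=\nu_A[c_{i-1},c_i]\ \ (i<n),\qquad \nu^n=\nu_{A,B}[c_{n-1},c_n],\qquad \nu=\nu_{A,B}[c_0,c_n].
\end{equation}
Suppose that they are finite for $A=A_{\min}$, and take this value of $A$. The measure $m=\nu_A[c_0-k,c_0]$ is finite by \eqref{fin1}. By repeated use of \eqref{comp}, starting from the innermost factor, both $\nu^n*\dots*\nu^1*m$ and $\nu*m$ are multiples of $\nu_{A,B}[c_0-k,c_n]$. Both are finite and nonzero. So they are proportional, and we can cancel $m$. Finally, a change of $A$ multiplies each measure by a power of $\varphi'(0)$, which is multiplicative under composition. We have proved:

\begin{lemma}\label{L1}
If the measures \eqref{chain} are finite for $A=A_{\min}$, then
\[
\nu^n*\dots*\nu^1=C\,\nu
\]
for every real $A$, with a constant $C\in(0,\infty)$ that does not depend on $A$.
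\end{lemma}

\section{One flow for two Jacobi ensembles}

On the set $0<x_1<\dots<x_n<1$ let
\[
w_n^\kappa(x;a,b)=\prod_{i<j}(x_j-x_i)^{2\kappa}\prod_ix_i^{a-1}(1-x_i)^{b-1}.
\]
Denote its integral by $S_n^\kappa(a,b)$, and the normalized law, the Jacobi ensemble, by $J_n^\kappa(a,b)$. Fix $a\ge1+2\kappa$ and set
\begin{equation}\label{par}
a^*=\frac{a+1}\kappa-1,\qquad \rho=2a^*-2,\qquad A=\Delta(\rho),\qquad c(t)=\rho+4t-k .
\end{equation}
For $t\ge1/\kappa$ we have $c(t)\ge\rho\ge k$. Note also that $k-4-\rho=k(1-a)/2$. For $\xi=(\xi_1,\dots,\xi_n)$ we write
\[
\varphi\cdot\xi=\big(\varphi(\xi_1),\dots,\varphi(\xi_n),\varphi(1)\big).
\]

\subsection{Adding a point}

First run the curve from the real line to $\infty$. Let $m\ge0$ and $b^*>0$, and take
\begin{equation}\label{stepy}
c=c\Big(\frac{m+1}\kappa\Big)=\rho+mk,\qquad \delta=2b^*,\qquad B=\Delta(\delta-2).
\end{equation}
In \eqref{basic}, replace the charge $c$ by $\rho$ at $0$ and $k$ at each of the points $0<y_1<\dots<y_m<y$. The left side stays free. By \eqref{coul}, the new Coulomb function is a Jacobi weight, and so is the one in $Z_{D_0}$. With $\xi_j=\psi_0(y_j)$, formula \eqref{spread} reads
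\[
w_{m+1}^{1/\kappa}(y_1,\dots,y_m,y;a^*,b^*)\,P
=w_m^{1/\kappa}(\xi;a^*,2/\kappa)\prod_j\psi_0'(y_j)\;\lambda_0^A\lambda_1^B\,\mu_y[c,c+\delta].
\]
Multiply by $dy_1\cdots dy_m\,dy$ and change variables from $y_j$ to $\xi_j$. The right side becomes the product of $w_m^{1/\kappa}(\xi;a^*,2/\kappa)\,d\xi$ and $\nu_{A,B}[c,c+\delta]$. On the left side $P$ is a probability measure and $(y_1,\dots,y_m,y)=\varphi_\eta\cdot\xi$. In particular, the total mass is
\begin{equation}\label{mass}
\big|\nu_{A,B}[c,c+\delta]\big|=S_{m+1}^{1/\kappa}(a^*,b^*)\big/S_m^{1/\kappa}(a^*,2/\kappa).
\end{equation}

Now run the curve from $\infty$ to the real line. Let $n\ge0$ and $b>0$, and take
\begin{equation}\label{stepx}
c=c(n+1),\qquad \delta=2+\frac{k(b-1)}2>0,\qquad B=\Delta(2-\delta).
\end{equation}
Then $-c=(k-4-\rho)-4n$. In the configuration of $Q_y$, replace the charge $-c$ by $k-4-\rho$ at $0$ and $-4$ at each of the points $0<x_1<\dots<x_n<y$. The partial sums on this side are at least $k-2$, so it is free. The corner $y$ of $D_0$ has the charge $-2$, and $\Delta(k-4-\rho)=A$. Let $Q$ be the new law and $\xi_i=\psi_0(x_i)$. Formulas \eqref{move} and \eqref{down} give
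\[
w_{n+1}^{\kappa}(x_1,\dots,x_n,y;a,b)\,Q
=C\,w_n^{\kappa}(\xi;a,1+\kappa)\prod_i\psi_0'(x_i)\;\lambda_0^A\lambda_1^B\,\mu_y[c,c+\delta].
\]
The same change of variables turns the right side into a product measure again. This proves:

\begin{lemma}\label{L2}
In both cases \eqref{stepy} and \eqref{stepx} the measure $\nu_{A,B}[c,c+\delta]$ is finite. Let $\varphi$ have the normalized law and be independent of $\xi$.

(i) In case \eqref{stepy}, if $\xi\sim J_m^{1/\kappa}(a^*,2/\kappa)$, then $\varphi\cdot\xi\sim J_{m+1}^{1/\kappa}(a^*,b^*)$.

(ii) In case \eqref{stepx}, if $\xi\sim J_n^{\kappa}(a,1+\kappa)$, then $\varphi\cdot\xi\sim J_{n+1}^{\kappa}(a,b)$.
\end{lemma}

\subsection{The flow}

Let $[c,c']$ be short and $c\ge\rho$. Continue it by further short intervals up to some $c''\ge c+k$. By \eqref{fin1} and \eqref{fin2}, Lemma~\ref{L1} applies. Since $A\le\Delta(c)$, the measure $\nu_A[c,c'']$ is finite. Hence each factor is finite, and in particular $\nu_A[c,c']$ is.

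For $1/\kappa\le t<t'$, cut $[c(t),c(t')]$ into short intervals, and let $\pi_{t,t'}$ be the $*$-product of the normalized measures $\nu_A$ of these intervals. By Lemma~\ref{L1}, refining the partition does not change the product. So $\pi_{t,t'}$ is well defined, and
\begin{equation}\label{semi}
\pi_{t',t''}*\pi_{t,t'}=\pi_{t,t''}.
\end{equation}
If $t'-t\ge1/\kappa$, the same lemma shows that $\pi_{t,t'}$ is the normalized measure $\nu_A[c(t),c(t')]$.

By \eqref{semi} and Kolmogorov's extension theorem, there are maps $\varphi_{t,t'}\sim\pi_{t,t'}$, independent over non-overlapping intervals, such that $\varphi_{t,t''}=\varphi_{t',t''}\circ\varphi_{t,t'}$ almost surely. Let $\varphi_{t,t}$ be the identity, and define
\[
X_H(t)=\varphi_{t,H}(1),\qquad 1/\kappa\le t\le H .
\]
Each map is increasing on $[0,1]$, and $\varphi_{t,t'}(1)<1$ for $t<t'$. Hence $X_H(t)<X_H(t')$.

The choice $b^*=2/\kappa$ in \eqref{stepy} gives $\delta=k$ and $B=B_0$, which is a step of the flow of length $1/\kappa$. The choice $b=1+\kappa$ in \eqref{stepx} gives $\delta=4$ and $B=B_0$, which is a step of length $1$. Induction with Lemma~\ref{L2} now yields our first main result.

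\begin{theorem}\label{T1}
Let $\kappa>1$ be real, $a\ge1+2\kappa$ and $a+1=\kappa(a^*+1)$. The flow $\varphi_{t,t'}$ generates both Jacobi ensembles: for all $N,M\ge1$,
\[
\big(X_{N+1}(i)\big)_{i=1}^N\sim J_N^\kappa(a,1+\kappa),\qquad
\big(X_{(M+1)/\kappa}(j/\kappa)\big)_{j=1}^M\sim J_M^{1/\kappa}(a^*,2/\kappa).
\]
\end{theorem}

For irrational $\kappa$ the two final times in Theorem~\ref{T1} are never equal. One more map, with another value of $B$, repairs this. Let $N,M\ge1$ be integers such that
\begin{equation}\label{bb}
b=M+1-\kappa N>0,\qquad b^*=N+1-M/\kappa>0 .
\end{equation}
Consider \eqref{stepy} with $m=M-1$ and \eqref{stepx} with $n=N-1$. With $r=2N-kM/2$, the two values of $\delta$ are $2+r$ and $2-r$. So both steps have $B=\Delta(r)$, and they end at the same point
\[
R=c(M/\kappa)+2+r=c(N)+2-r .
\]
Both measures are finite by Lemma~\ref{L2}. By \eqref{lam} they remain finite when $A$ is lowered to $A_{\min}$.

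Put $H=\max(N,M/\kappa)$. Let $\phi$ be independent of the flow, with the normalized law $\nu_{A,B}[c(H),R]$. By Lemma~\ref{L1}, for $t=N$ and for $t=M/\kappa$ the map $\phi\circ\varphi_{t,H}$ has the normalized law $\nu_{A,B}[c(t),R]$. It is independent of the flow before time $t$. So Theorem~\ref{T1} and Lemma~\ref{L2} give the laws of the points $x_i=\phi(X_H(i))$ and $y_j=\phi(X_H(j/\kappa))$. These points are values of one increasing function, and we obtain:

\begin{theorem}\label{T2}
Let $\kappa,a,a^*$ be as in Theorem~\ref{T1}, and let \eqref{bb} hold. There is a coupling of $x\sim J_N^\kappa(a,b)$ and $y\sim J_M^{1/\kappa}(a^*,b^*)$ in which, almost surely, $x_i-y_j$ has the same sign as $i-j/\kappa$ for all $i,j$.
\end{theorem}

{\it Remark.} If $\kappa$ is rational, some labels coincide, and then so do the points. For integer $\kappa$ and $M=\kappa N$ we get $x_i=y_{\kappa i}$, which realizes the second identity in \cite[Theorem 2]{Fo} for these $a$.

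\section{The soft edge}

Let $L_N^\kappa(b)$ be the Laguerre ensemble, with density proportional to
\[
\prod_{i<j}(u_i-u_j)^{2\kappa}\prod_iu_i^{b-1}e^{-\kappa u_i},\qquad u_1>\dots>u_N>0 .
\]
If $x\sim J_N^\kappa(a,b)$, then by dominated convergence
\begin{equation}\label{lag}
\big(a(1-x_i)/\kappa\big)_{i\le N}\longrightarrow L_N^\kappa(b)\quad\text{in total variation as }a\to\infty .
\end{equation}

Let $\kappa>1$ and $M=\lfloor\kappa N\rfloor$, so that $b\in(0,1]$ and $b^*\in[1,2)$ in \eqref{bb}. Let $a\to\infty$ in Theorem~\ref{T2}, and note that $\kappa a^*/a\to1$. The marginals converge, so the couplings are tight, and weak inequalities pass to the limit. We obtain a coupling of $u\sim L_N^\kappa(b)$ and $v\sim L_M^{1/\kappa}(b^*)$ with
\[
u_i\ge v_j/\kappa\ \text{ if }i\le j/\kappa,\qquad u_i\le v_j/\kappa\ \text{ if }i\ge j/\kappa .
\]
The soft edge limit of the Laguerre ensemble is given by \cite[Theorem 1.4]{RRV}. For bounded positive $b,b^*$ it says that, as $N\to\infty$,
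\[
\Big(\frac{u_i-4N}{2^{4/3}N^{1/3}}\Big)_{i\ge1}\Rightarrow\Airy_\beta,\qquad
\Big(\frac{v_j-4M}{2^{4/3}M^{1/3}}\Big)_{j\ge1}\Rightarrow\Airy_{4/\beta}
\]
in finite-dimensional distributions. We have $4M/\kappa=4N+O(1)$ and $M^{1/3}/\kappa\sim\kappa^{-2/3}N^{1/3}$. Take a subsequential limit of the couplings once more. The case $\kappa<1$ follows by exchanging the two processes, and $\kappa=1$ is trivial. This is our second main result.

\begin{theorem}\label{T3}
For every $\beta>0$, with $\kappa=\beta/2$, there is a coupling of $\Airy_\beta=(\alpha_i)$ and $\Airy_{4/\beta}=(\alpha_j^*)$ such that almost surely, for all $i,j\ge1$,
\[
\alpha_i\ge\kappa^{-2/3}\alpha_j^*\ \text{ if }\ \kappa i\le j,\qquad
\alpha_i\le\kappa^{-2/3}\alpha_j^*\ \text{ if }\ \kappa i\ge j .
\]
\end{theorem}

Let $F_\beta^{(i)}$ be the distribution function of $\alpha_i$, and put $F_\beta^{(0)}=0$. Theorem~\ref{T3} gives, for all $\beta>0$, $i\ge1$ and $t\in\R$,
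\begin{equation}\label{tw}
F_{4/\beta}^{(\lfloor\kappa i\rfloor)}(\kappa^{2/3}t)\ \le\ F_\beta^{(i)}(t)\ \le\ F_{4/\beta}^{(\lceil\kappa i\rceil)}(\kappa^{2/3}t).
\end{equation}
Each $F_\beta^{(i)}$ is a boundary value of a solution of \eqref{qp}, see \cite{BV}. So \eqref{tw} is a relation, valid at every finite $t$, between the quantum Painlev\'e II equations with parameters $\kappa$ and $1/\kappa$.

\section{The bulk}

Let $\xi=(\xi_i)_{i\in\Z}$, with $\xi_0=0$, be the increasing enumeration of the Palm version of $\Sine_\beta$. Let $\xi^*$ be the same for $\Sine_{4/\beta}$. The central limit theorem for the counting function~\cite{KVV} and the ergodic theorem give
\begin{equation}\label{lln}
\xi_i/i\to2\pi,\qquad \xi^*_i/i\to2\pi\qquad\text{almost surely as }i\to\infty .
\end{equation}
So the scale of these sequences can be recovered from their ratios. We therefore work with the {\it shape} of an increasing function $X$ at a label $t$, that is, with the function
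\[
g\mapsto\frac{X(t+g)-X(t)}{X(t+1)-X(t)} .
\]
Here $g$ runs over $\Z$ if $X$ is a sequence, and over the countable group $\Gamma=\Q+\Q/\kappa$ otherwise. Convergence of shapes is meant in finite-dimensional distributions.

\medskip
\noindent{\it Shapes on the two lattices.} Let $u\sim L_N^\kappa(b)$ with fixed $\kappa,b>0$. The empirical measure of $u/N$ tends to the Marchenko-Pastur law, which has a positive density $\sigma$ on $(0,4)$. By \cite[Theorem 1]{JV}, $2\pi\sigma(p)(u-pN)\Rightarrow\Sine_\beta$ for each $p\in(0,4)$. Recall also that $\Sine_\beta$ is invariant under reflection.

Let $f$ be a continuous function of finitely many coordinates of a shape, with $0\le f\le1$. Let $f_i$ be its value at the shape of $-u$ at $i$, defined arbitrarily for the boundedly many $i$ near $1$ and $N$. Fatou's lemma and the definition of the Palm law give
\begin{align*}
\liminf_{N\to\infty}\frac1N\,\E\sum_if_i
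&\ge\int_0^4\liminf_{N\to\infty}\E\sum_if_i\,\mathbf 1\{0\le u_i-pN\le1\}\,dp\\
&\ge\int_0^4\sigma(p)\,dp\cdot\E f(\xi/\xi_1)=\E f(\xi/\xi_1).
\end{align*}
The same holds for $1-f$. Hence the shape at a uniformly chosen label converges in law to $\xi/\xi_1$.

Now let $\kappa>1$, and write $X_H^{a^*}$ to show the dependence on the parameter. Let $H\to\infty$ through the integers. Choose $a^*=a^*(H)\ge H^2$ so large that the following holds: for this and all larger values of $a^*$, the Jacobi ensembles of Theorem~\ref{T1} with at most $2\kappa H$ points are within $1/H$ of their limits \eqref{lag}. Fix $s\ge0$. At a uniformly chosen label, the shapes of the sequences
\begin{equation}\label{latt}
i\mapsto X^{a^*+2s}_H(i),\qquad j\mapsto X^{a^*+2s}_{\lfloor\kappa H\rfloor/\kappa}(j/\kappa)
\end{equation}
then converge in law to $\xi/\xi_1$ and to $\xi^*/\xi^*_1$.

\medskip
\noindent{\it Shifting the label.} We need the same convergence on the shifted lattices, where the points are no longer Jacobi ensembles. By \eqref{par}, the label $t+s$ with the parameter $a^*$ gives the same value of $c$ as the label $t$ with the parameter $a^*+2s$. So after this shift the two flows differ only in the exponent $A$.

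Fix $s\ge0$, $p\in(0,1)$ and a finite set $G\subset\Gamma$ containing $0$ and $1$. Let $t=pH+O(1)$ and $H'=H+O(1)$. For small $\varepsilon>0$ let $t_2\in\Z/\kappa$ satisfy $t_2=(1+\varepsilon)t+O(1)$. Appendix B shows that the effect of $A$ is small: for large $H$,
\begin{equation}\label{tv}
d_{\rm TV}\Big(\big(X^{a^*}_{t_2}(t+s+g)\big)_{g\in G},\ \big(X^{a^*+2s}_{t_2-s}(t+g)\big)_{g\in G}\Big)=O(\sqrt\varepsilon).
\end{equation}

Let $I$ be the smallest interval containing the points of the first vector in \eqref{tv}. It lies between two points of the Jacobi ensemble $X^{a^*}_{t_2}(j/\kappa)$ whose labels differ by $O(1)$. A fraction $\varepsilon/(1+\varepsilon)+o(1)$ of this ensemble lies to their right. By \eqref{lag} and the Marchenko-Pastur law, the ratio of the distances of these two points from $1$ tends to $1$. Hence $|I|/\mathrm{dist}(I,1)\to0$ in probability.

The remaining maps of both flows are univalent in $\C\setminus[1,\infty)$. By Koebe's distortion theorem, they change ratios of lengths inside $I$ by factors $1+o(1)$. Couple the vectors in \eqref{tv} optimally, and let $H\to\infty$ and then $\varepsilon\to0$. We conclude that the shape of $X_H^{a^*}$ at $t+s$ and the shape of $X_{H'}^{a^*+2s}$ at $t$ can be coupled so that their coordinates in $G$ differ by factors tending to $1$ in probability.

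\medskip
\noindent{\it The limit.} Let $\tau$ be uniform on $[0,H]$ and independent of the flow. Let $Y_H$ be the shape of $X_H^{a^*}$ at $\tau$; each of its coordinates is defined with probability tending to $1$.

Write $\tau=\lfloor pH\rfloor+s$, with $p$ and $s$ independent and uniform on $(0,1)$. Apply the comparison just proved with $H'=H$, and average over $p$ and $s$ by dominated convergence. By \eqref{latt}, the restriction of $Y_H$ to $\Z$ converges in law to $\xi/\xi_1$. Up to an error $o(1)$ in total variation, $\tau$ is also a uniform point of $(\Z/\kappa)\cap[0,H]$ plus an independent uniform $s\in(0,1/\kappa)$. The same argument with $H'=\lfloor\kappa H\rfloor/\kappa$ shows that $\big(Y_H(j/\kappa)/Y_H(1/\kappa)\big)_j$ converges in law to $\xi^*/\xi_1^*$.

By monotonicity, every coordinate $Y_H(g)$, $g\in\Gamma$, is tight. Let $Y$ be a subsequential limit. It is nondecreasing, and we may write
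\begin{equation}\label{ylim}
Y(i)=\xi_i/\xi_1,\qquad Y(j/\kappa)=Y(1/\kappa)\,\xi_j^*/\xi_1^* .
\end{equation}
Let $g\in\Gamma$. The laws of $\tau$ and $\tau+g$ differ by $o(1)$ in total variation. The reciprocal of $Y_H(g+1)-Y_H(g)$ is an increment of the shape at $\tau+g$, so it is tight. It follows that $Y(g+1)>Y(g)$ almost surely, and that the shape of $Y$ at $g$ has the same law as $Y$.

By \eqref{lln}, \eqref{ylim} and monotonicity, $Y(g)/g$ tends to a limit $\ell\in(0,\infty)$ as $g\to\infty$. Put $X=2\pi Y/\ell$. The function $X(g+\cdot)-X(g)$ is obtained from the shape of $Y$ at $g$ by the same normalization. So $X$ has stationary increments on $\Gamma$. Comparing slopes in \eqref{ylim} gives $X(i)=\xi_i$ and $\kappa X(j/\kappa)=\xi_j^*$.

The function $g\mapsto\E X(g)$ is additive and nondecreasing, and $\E\xi_1=2\pi$. Hence $\E|X(g)-X(g')|=2\pi|g-g'|$. The extension $X(t)=\inf\{X(g):g\in\Gamma,\ g>t\}$ therefore agrees almost surely with $X$ on $\Gamma$ and is continuous in $L^1$. So its increments are stationary under all real shifts.

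For $\kappa<1$, take the process $X^*$ constructed for $4/\beta$ and put $X(t)=X^*(\kappa t)/\kappa$. For $\kappa=1$ the two lattices coincide, and one can take $X(t)=\xi_{\lfloor t+U\rfloor}$ with an independent $U$ uniform on $(0,1)$. We have reached the third main result.

\begin{theorem}\label{T4}
For every $\beta>0$, with $\kappa=\beta/2$, there is a random nondecreasing function $X:\R\to\R$, with $X(0)=0$ and stationary increments, such that for every real $s$:

(i) the sequence $\big(X(s+i)-X(s)\big)_{i\in\Z}$ is the Palm version of $\Sine_\beta$;

(ii) the sequence $\kappa\big(X(s+j/\kappa)-X(s)\big)_{j\in\Z}$ is the Palm version of $\Sine_{4/\beta}$.
\end{theorem}

{\it Remark.} The preimage of an interval under $X$ is an interval. So if a bounded interval contains $n$ of the points $X(i)$ and $n^*$ of the points $X(j/\kappa)$, then $|\kappa n-n^*|\le1+\kappa$. This holds for all intervals at once, although the fluctuations of each count are unbounded.

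\section{Open problems}

The flow of Theorem~\ref{T1} is explicit, but the objects in Theorems~\ref{T3} and~\ref{T4} were obtained along subsequences. We have not proved that the full limits exist. For irrational $\beta$ it is natural to ask whether the properties in Theorem~\ref{T4} determine the law of $X$.

A full limit at the soft edge would give a Tracy-Widom law for each real label. One would like to find these laws among the boundary values of solutions of \eqref{qp}, and to relate them to the Calogero system of \cite{Ru} when $\kappa$ is an integer.

Our couplings are couplings of spectra. A coupling of the random operators themselves, as asked for in \cite{Vi}, remains to be found. The circular ensembles should require a radial version of section 2. A discrete version might explain the symmetry $q\leftrightarrow t$ of Macdonald processes in the same way.

\appendix
\setcounter{section}{1}\setcounter{equation}{0}
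\section*{Appendix A: proof of formula \eqref{move}}

The two configurations give the same charges to the corners of $D$. By M\"obius covariance, $Z_D'/Z_D$ does not depend on $\psi$. A M\"obius map of $\HH$ multiplies $Z'/Z$ and $Z_D'/Z_D$ by the same factor. So we may assume that $e=\infty$ and, by symmetry, that the free side is the left one.

Let $z_1,\dots,z_l<w$ be the points charged in either configuration, with charges $\rho_i$ and $\rho_i'$, some of which may vanish. Let $r$ be the charge at $w^-$. In the notation of \eqref{sle}, put
\[
M_t=\prod_ig_t'(z_i)^{\Delta(\rho_i)}\prod_{i<j}|V_i-V_j|^{\rho_i\rho_j/2k}\prod_{i,v}|V_i-V_v|^{\rho_i\rho_v/2k}.
\]
Here $i,j\le l$, and $v$ runs over $w^-$, $w^+$, the charged points of the right side, and the tip, for which $V_v=W$ and $\rho_v=2$. Define $M_t'$ in the same way and let $R_t=M_t'/M_t$, so that $R_0=Z'/Z$.

By It\^o's formula, $R_t$ is a local martingale under $P$, with
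\[
\frac{dR_t}{R_t}=\frac1{\sqrt k}\sum_i\frac{\rho_i'-\rho_i}{W-V_i}\,dB .
\]
This is the computation of \cite[Theorem 6]{SW}. Collisions of $W$ with the other $V_v$ do no harm, since $R_t$ contains no factor $W-V_v$ and \eqref{sle} holds in integrated form~\cite[section 2.2]{MS}.

Let $\tau_n$ be the first time at which $\eta$ leaves the disk of radius $n$ or comes within $1/n$ of the convex hull of the $z_i$. By Girsanov's theorem, $dP'/dP=R_{\tau_n}/R_0$ for the curve stopped at $\tau_n$. The side is free for both laws, so $\tau_n\to\infty$ under both. We will show that
\begin{equation}\label{rlim}
R_t\to Z_D'/Z_D\in(0,\infty)
\end{equation}
along every simple curve from $w$ to $\infty$ that avoids $(-\infty,w)$. The densities then have a finite limit under $P'$ as well as under $P$. Hence $P'$ has no singular part, and $dP'/dP=(Z'_D/Z_D)/R_0$. This is \eqref{move}.

The domain $D$ is a Jordan domain on the sphere. Let $G:D\to\HH$ be conformal with $G(\infty)=\infty$, and put $h_t=g_t\circ G^{-1}$. The set $G(\eta[t,\infty))$ is a half-line $[L_t,\infty)$ with $L_t\to\infty$. By reflection, $h_t$ is univalent in $\C\setminus[L_t,\infty)$, and it maps $(-\infty,L_t)$ onto $(-\infty,W_t)$. Put $q_t=h_t'(0)$. Koebe's distortion and one-quarter theorems give
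\[
h_t(z)-h_t(0)=q_t(z+o(1)),\qquad h_t'(z)=q_t(1+o(1)),\qquad W_t-h_t(0)\ge q_tL_t/4,
\]
the first two uniformly for bounded $z$.

We have $V_i=h_t(G(z_i))$ and $V_{w^-}=h_t(G(w))$. For every other $v$ we have $V_v\ge W_t$, so $|V_i-V_v|=(V_v-h_t(0))(1+o(1))$. Since $\sum\rho_i=\sum\rho_i'$, these factors contribute $1+o(1)$ to $R_t$. The remaining factors of $M_t$ equal $Z_D(1+o(1))$, computed with $\psi=G$, times $q_t$ to the power
\[
\sum_i\Delta(\rho_i)+\sum_{i<j}\frac{\rho_i\rho_j}{2k}+\sum_i\frac{r\rho_i}{2k}=\Delta\Big(r+\sum_i\rho_i\Big)-\Delta(r).
\]
This power is the same for the two configurations, and \eqref{rlim} follows.

\setcounter{section}{2}\setcounter{equation}{0}
\section*{Appendix B: proof of estimate \eqref{tv}}

The implied constants may depend on $\kappa$ and $s$, but not on $\varepsilon$ or $H$. Put $\theta=1/\kappa$. Write $t_2=(n+1)\theta$, and choose $t_1=(m+1)\theta=(1-\varepsilon)t+O(1)$, with integers $m<n$. Let $c_1=c(t_1)$ and $c_2=c(t_2)$, computed with the parameter $a^*$. Cut $[c_1,c_2]$ into short intervals whose endpoints include all $c(t+s+g)$, $g\in G$.

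The two vectors in \eqref{tv} are the same function of the independent maps attached to these intervals. For the first vector the exponent is $A=\Delta(\rho)$, and for the second it is $A'=\Delta(\rho+4s)$. As $A$ varies, the joint laws of the maps form an exponential family, with statistic $\sum\log\lambda_0$. By Lemma~\ref{L1}, its log-partition function is, up to an additive constant, the convex function
\[
\Phi(A)=\log\big|\nu_A[c_1,c_2]\big| .
\]

We can compute $\Phi$ at the points $A_i=\Delta(\rho+ik)$, for integers $0\le i\le m$. Cut $[c_1,c_2]$ into intervals of length $k$. Lemma~\ref{L1} and \eqref{mass} give
\[
\Phi(A_i)=\mathrm{const}+\sum_{j=m}^{n-1}\log T(j-i,\,a^*+2i\theta),\qquad
T(j,a)=\frac{S_{j+1}^\theta(a,2\theta)}{S_j^\theta(a,2\theta)} .
\]
By Selberg's integral~\cite[Chapter 4]{Fb},
\[
T(j,a)=\frac{\Gamma(a+j\theta)\,\Gamma(a+(j+1)\theta)\,\Gamma((j+1)\theta)\,\Gamma((j+2)\theta)}{\Gamma(\theta)\,\Gamma(a+(2j+1)\theta)\,\Gamma(a+(2j+2)\theta)} .
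\]
The denominator does not change under $(j,a)\mapsto(j-i,a+2i\theta)$.

Fix an integer $l\ge1$ with $2lk\ge4s$, so that $A,A'\in[A_0,A_{2l}]$. For large $z$ the first two derivatives of $\log\Gamma(z)$ are $O(\log z)$ and $O(1/z)$. Hence, for large $H$,
\begin{gather*}
\Phi(A_0)-2\Phi(A_l)+\Phi(A_{2l})=O\Big(\sum_{j=m}^{n-1}\frac1j\Big)=O(\varepsilon),\\
\Phi(A_{2l})-\Phi(A_0)=O(H\log a^*).
\end{gather*}
The interval $[A_0,A_{2l}]$ has length of order $a^*\ge H^2$, and $A_l$ is within $O(1)$ of its midpoint. Let $\Psi\ge0$ be the difference between the chord of $\Phi$ over this interval and $\Phi$ itself. The two estimates give
\[
\Psi(A_l)=O(\varepsilon)+O\Big(\frac{H\log a^*}{a^*}\Big)=O(\varepsilon).
\]
As $\Psi$ is concave and nonnegative, $\Psi\le3\Psi(A_l)$ on the whole interval. The Hellinger affinity of the two joint laws of the maps is therefore
\[
\exp\Big(\Phi\Big(\frac{A+A'}2\Big)-\frac{\Phi(A)+\Phi(A')}2\Big)\ge\exp\Big(-\Psi\Big(\frac{A+A'}2\Big)\Big)\ge1-O(\varepsilon).
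\]
Their total variation distance is thus $O(\sqrt\varepsilon)$, which proves \eqref{tv}.

\end{document}
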